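\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[authoryear,round]{natbib}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\II}{\mathbb I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cI}{\mathcal I}
\newcommand{\BH}{B_{\mathsf H}}
\newcommand{\dH}{d_{\mathsf H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{\textsc{Optimal sensitivity and threshold breakdown\\ in general statistical models}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

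\begin{abstract}
The $m$-sensitivity of an estimator is the largest change caused by replacing $m$ of its $n$ observations, and the threshold breakdown point is its inverse. We determine how small the sensitivity can be made. In every dominated model with a bounded Hilbert-valued parameter, the best tradeoff between risk and sensitivity equals, up to absolute constants, the squared distance that the parameter can travel along a reversible random walk through uncontaminated samples. A consequence is a square-root law: whenever error $\delta$ is achievable under $k$ replacements, so is $m$-sensitivity $O(\delta\sqrt{m/k})$. We then bound the sensitivity of an arbitrary statistic from below in terms of its influence function. This gives a Cram\'er--Rao type inequality for the sensitivity in every regular parametric model. In linear and logistic regression with sub-Gaussian design, one estimator attains this bound up to constants for all $m$ at once. In linear regression with a replicated design the square-root law is sharp instead, so Fisher information and contamination risk do not determine the optimal sensitivity. For Gaussian location the inequality gives the exact leading constant in an intermediate range of $m$.
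\end{abstract}

\section{Introduction}

\citet{ke} measure the robustness of an estimate by the number of observations that must be replaced to move it by a given amount. They compute this threshold breakdown point, and the inverse quantity called the $m$-sensitivity, for univariate M-estimators, and they point to regression and multivariate estimation as the next step. The classical measures of robustness became useful through their optimality theories: Huber's for the maximum bias and Hampel's for the influence function. The corresponding question for the finite sample measures is the following.
\begin{quote}
\emph{Among all accurate estimators of a parameter, how little can one move when $m$ observations are replaced, and which one moves the least?}
\end{quote}
Population arguments do not answer it. In dimension $d$, the sampling error $\sqrt{d/n}$ hides the contamination bias $m/n$ until $m$ reaches $\sqrt{nd}$. A linear approximation does not answer it either, because the best estimators are far from linear on contaminated samples. Our results fall into three groups.
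\begin{enumerate}[(a)]
\item \emph{A minimax theorem for arbitrary models.} Theorem~\ref{thm:dual} characterizes the optimal tradeoff between risk and sensitivity, for all $n$ and $m$ and up to absolute constants. It needs no smoothness and no finite dimension. The least favorable prior of decision theory is replaced by a least favorable random walk. It follows that robustness always implies stability, at a square-root rate.
\item \emph{An information inequality.} Theorem~\ref{thm:flow} relates the sensitivity of any bounded statistic, under any distribution, to its influence function. Theorem~\ref{thm:CR} deduces that, in every regular $d$-dimensional model with normalized Fisher information and for $m\le\sqrt{nd}$, every nontrivial estimator has sensitivity at least a constant times
\begin{equation}\label{eq:rate}
r(m):=\frac{\sqrt{md}}{n}+\frac mn\sqrt{\min\Bigl\{d,\ \log\Bigl(e+\frac{nd}{m^2}\Bigr)\Bigr\}}.
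\end{equation}
\item \emph{Optimal estimators.} A modification of a convex M-estimator attains the whole curve \eqref{eq:rate} in linear and logistic regression (Theorem~\ref{thm:M}). With a replicated design, the optimum in linear regression is polynomially larger and is given by the square-root law (Theorem~\ref{thm:rep}). Thus neither of our two general bounds can be improved. Theorem~\ref{thm:exact} shows that the information inequality can be exact, constant included.
\end{enumerate}

\subsection{Related Literature}

The population theory begins with the minimax bias property of the median \citep{huber} and the optimal bounded influence estimators \citep{hampel}. \citet{hs} showed that the two theories separate in higher dimensions. Locally linear estimators have a bias that grows like $\sqrt d$, which minimum distance estimators \citep{dl} avoid. The curve \eqref{eq:rate} connects these cases: $nr(m)/m$ falls from order $\sqrt d$ at $m=1$ to order one at $m=\sqrt{nd}$. Minimax rates under contamination, as in \citet{cgr}, concern the distance to the true parameter and describe the range $m\gtrsim\sqrt{nd}$.

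The $m$-sensitivity goes back to the local sensitivity of \citet{nrs}. Besides \citet{ke}, several papers compute or bound versions of it for a given estimator \citep{bgm,mr,afn}. \citet{clb} study minimax risk under stability constraints that involve one observation.

The closest work is that of \citet{ikms}, whose root mean square criterion we adopt. For the Gaussian mean, they prove that every rate-optimal estimator has sensitivity at least of order $m/n+\sqrt{md}/n$. They match this up to logarithmic factors with an estimator, tuned to $m$, derived from \citet{cdmm}. The latter paper also shows how to recover the clean least squares fit under Gaussian design, again up to logarithms. Our lower bound holds in all regular models and does not require rate optimality. Our upper bounds lose no logarithms. We know of no earlier characterization for general models.

Several of our tools are borrowed. The duality between reversible Markov chains and Lipschitz maps into Hilbert space, and the use of the resolvent, are due to \citet{ball}. Controlling the average derivative of a map that is Lipschitz only at large scales is the theme of the discretization theorem of \citet{bourgain}. Our argument for it is different and uses a piecewise deterministic process in the sense of \citet{davis}. The block resampling that yields $\sqrt{md}/n$, and the idea of evaluating an estimator at nearby typical samples, appear in \citet{ikms} and \citet{cdmm}. The Steiner point is a classical Lipschitz selection \citep{py}.

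\subsection{Organization of the Paper}

Section~\ref{sec:def} gives the definitions. Section~\ref{sec:dual} contains the minimax theorem and the square-root law, and Section~\ref{sec:info} the information inequality. Section~\ref{sec:opt} presents models in which the bounds are attained, and Section~\ref{sec:end} concludes. The proofs are in the Appendix.

\section{Sensitivity and Threshold Breakdown}\label{sec:def}

Let $\cX$ be a Polish space. Write $\dH$ for the Hamming distance on $\cX^n$ and $\BH(x,m)=\{y:\dH(x,y)\le m\}$. An estimator is a universally measurable map $T$ from $\cX^n$ to a separable Hilbert space $H$.

\begin{definition}[\citealp{ke}]
The $m$-sensitivity and the threshold breakdown point of $T$ at $x\in\cX^n$ are
\begin{align*}
\eta_m(T,x)&=\sup_{y\in\BH(x,m)}\|T(y)-T(x)\|,\\
\mathrm{BP}_\eta(T,x)&=\tfrac1n\min\{m:\ \|T(y)-T(x)\|\ge\eta\text{ for some }y\in\BH(x,m)\}.
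\end{align*}
\end{definition}

In particular, $\eta_m(T,x)<\eta$ implies $\mathrm{BP}_\eta(T,x)>m/n$, and $\eta_m(T,x)>\eta$ implies $\mathrm{BP}_\eta(T,x)\le m/n$. Let $\cP$ be a family of laws on $\cX$ and let $\theta:\cP\to H$ be the parameter. Under $P$, the sample $X=(X_1,\dots,X_n)$ has law $P^n$.

\begin{definition}
The risk and the sensitivity of $T$ over the model are given by
\[
R(T)^2=\sup_{P\in\cP}\EE_P\|T(X)-\theta(P)\|^2,\qquad S_m(T)^2=\sup_{P\in\cP}\EE_P\,\eta_m(T,X)^2 .
\]
The optimal tradeoff with weight $\lambda$ is
\[
V_m(\lambda)=\inf_T\sup_{P\in\cP}\EE_P\bigl[\|T(X)-\theta(P)\|^2+\lambda\,\eta_m(T,X)^2\bigr].
\]
\end{definition}

A mean square is used because rounding to a grid can hide the sensitivity on an event of small probability. Expectations of suprema are outer expectations, so in lower bounds $\eta_m$ may be replaced by a measurable majorant. The letters $c,C$ denote positive constants that may change from line to line and never depend on $n$, $d$ or $m$.

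\section{Least Favorable Walks}\label{sec:dual}

In this section we assume only that $\cP$ is dominated by a $\sigma$-finite measure and that $\theta(\cP)$ is bounded.

\subsection{A Minimax Theorem}

\begin{definition}
An \emph{$m$-walk} consists of a finitely supported prior $\pi$ on $\cP$ and a Markov kernel $Q$ on $\cX^n$ that is reversible with respect to $\bar P_\pi=\sum_P\pi(P)P^n$ and changes at most $m$ observations per step.

Draw $P\sim\pi$ and $X^0\sim P^n$. Run the chain for $N$ steps, where $N$ is independent and geometric on $\{0,1,\dots\}$ with mean $\lambda$. Then draw $P'$ from the posterior $\pi(\cdot\mid x)$ evaluated at the final sample $x=X^N$. The \emph{value} of the walk is $\frac12\EE\|\theta(P)-\theta(P')\|^2$, and $D_m(\lambda)$ is the supremum of the value over all $m$-walks.
\end{definition}

Every sample visited by a walk has the law of an uncontaminated sample. An accurate estimator must therefore follow the parameter along the walk, while an insensitive estimator can only follow it slowly. This conflict is the only obstruction.

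\begin{theorem}\label{thm:dual}
For all $n$, $m$ and $\lambda\ge1$,
\[
\tfrac12\,D_{2m}(\lambda)\ \le\ V_m(\lambda)\ \le\ 12\,D_{2m}(\lambda).
\]
\end{theorem}

At $\lambda=0$ the value of a walk is the Bayes risk of $\pi$, so the result extends the classical minimax theorem. Against a fixed walk, the best response is the posterior mean averaged along the walk.

The theorem can also be stated with a constraint on the risk. Call
\[
\lambda_m(\delta)=\inf\{\lambda\ge0:\ D_{2m}(\lambda)>\delta^2\}
\]
the \emph{escape time}. The optimal sensitivity is the accuracy divided by the square root of the escape time.

\begin{corollary}\label{cor:escape}
Suppose $1<\lambda_m(\delta)<\infty$. Every $T$ with $R(T)\le\delta/2$ has $S_m(T)\ge\delta/(2\sqrt{\lambda_m(\delta)})$. Some $T$ has $R(T)\le4\delta$ and $S_m(T)\le4\delta/\sqrt{\lambda_m(\delta)}$.
\end{corollary}

\subsection{The Square-Root Law}

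An estimator with error $\delta$ under $k$ replacements may jump by $\delta$ when one observation is changed. The next result shows that this can always be repaired.

\begin{corollary}\label{cor:sqrt}
For integers $j\ge1$ and all $\lambda\ge1$, we have $V_m(j\lambda)\le48\,V_{jm}(\lambda)$. In particular, suppose that some estimator $T_0$ and some $\delta>0$ satisfy
\[
\sup_{P\in\cP}\EE_P\sup_{y\in\BH(X,k)}\|T_0(y)-\theta(P)\|^2\le\delta^2 .
\]
Then for each $1\le m\le k$ there is an estimator $T$ with
\[
R(T)\le16\,\delta\qquad\text{and}\qquad S_m(T)\le22\,\delta\sqrt{m/k}.
\]
\end{corollary}

The constants do not depend on the model or on the dimension. Any mean square guarantee under adversarial replacement, parametric or not, thus yields a sensitivity guarantee at every smaller scale.

\section{An Information Inequality for the Sensitivity}\label{sec:info}

\subsection{Sensitivity and the Influence Function}

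Fix any law $P$ and any bounded statistic $T:\cX^n\to\RR^d$. Its finite sample influence function is
\[
\psi_T(x)=\sum_{i=1}^n\bigl(\EE[T(X)\mid X_i=x]-\EE\,T(X)\bigr),\qquad x\in\cX .
\]
A \emph{test field} is a measurable map $b:\cX\times\RR^k\to\RR^k$ with two properties. First, $\int b(x,z)\,dP(x)=0$ for every $z$. Second, the supremum norm and the Lipschitz constant of $b(x,\cdot)$ are bounded by a $P$-integrable function of $x$. Put
\[
f(x,z)=\ip{z}{b(x,z)}-\dv_z b(x,z),
\]
and let $f_+$ and $f_-$ be the positive and negative parts of $f$.

\begin{theorem}\label{thm:flow}
Let $Z\sim N(0,I_k)$ be independent of $X\sim P^n$, and write $\eta=\eta_m(T,X)$. For every test field and every $d\times k$ matrix $A$,
\begin{equation}\label{eq:flow}
\EE\bigl[\ip{AZ}{\psi_T(X_1)}f(X_1,Z)\bigr]\le\frac1m\,\EE\Bigl[\eta\,\|AZ\|\sum_{i=1}^nf_+(X_i,Z)\Bigr]+\EE\Bigl[\eta\,\Bigl\|A\sum_{i=1}^nb(X_i,Z)\Bigr\|\Bigr].
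\end{equation}
\end{theorem}

The left side is the first order response of $T$, in the direction $AZ$, to the perturbation $f(\cdot,Z)$ of $P$. The first term on the right is the bound one would expect for a linear statistic. The second term accounts for all nonlinearity, without any smoothness assumption on $T$. In the proof the sample is perturbed forever, while $Z$ moves at exactly the speed that keeps the sample distributed as $P^n$.

\subsection{Regular Models}

\begin{enumerate}
\item[(A)] The model is $\{P_\theta:\theta\in\Theta\}$, where $\Theta\subset\RR^d$ is a closed ball of radius $\varrho$. The map $\theta\mapsto P_\theta$ is continuous in total variation. In the interior it is differentiable in total variation, with derivative $s_\theta\,dP_\theta$ and $\EE_\theta\|s_\theta\|^2\le d\,\cI$.
\end{enumerate}
Thus $\cI$ bounds the average eigenvalue of the Fisher information. Let $\varphi$ and $\bar\Phi$ be the standard normal density and upper tail, and let $p_a=2\bar\Phi(a)$.

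\begin{theorem}\label{thm:CR}
Assume (A), and let $R(T)\le\beta\varrho$ with $\beta<1$. For $1\le m\le n$ and every $a\ge0$,
\begin{equation}\label{eq:CR}
S_m(T)\ge\frac{1-\beta}{\sqrt\cI}\,\max\Biggl\{\frac{\sqrt{md}}n,\ \ \frac mn\cdot\frac{\varphi(a)/\bar\Phi(a)}{\zeta\sqrt{1+(a^2+1)/d}+2m/\sqrt{ndp_a}}\Biggr\},
\end{equation}
where $\zeta=1$ in general and $\zeta=1/2$ if the scores are symmetrically distributed. Consequently, with an absolute constant $c$,
\[
S_m(T)\ge c\,(1-\beta)\,\cI^{-1/2}\,r(m)\qquad\text{for }m\le\min\{n,\sqrt{nd}\}.
\]
\end{theorem}

The hypothesis on $T$ says only that it does better than reporting the center of $\Theta$. So sacrificing statistical efficiency cannot bring the sensitivity below this curve.

\section{Optimal Estimators}\label{sec:opt}

Throughout this section $\Theta$ is the closed unit ball of $\RR^d$.

\subsection{Convex M-estimators}

Let $\rho(x,t)$ be convex and differentiable in $t\in\RR^d$, let $\psi=\nabla_t\rho$, and let $\hat\theta$ minimize $\sum_i\rho(x_i,t)$. We assume the following for a constant $M\ge1$ and every $\theta\in\Theta$.
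\begin{enumerate}
\item[(B1)] $\EE_\theta\psi(X_1,\theta)=0$, and $\|\psi(x,t)\|\le M\sqrt d$ for all $x$ and $t$.
\item[(B2)] There is a map $w:\cX\to\RR^d$, which may depend on $\theta$, with $\EE_\theta\exp(\ip v{w}^2/M^2)\le2$ for all unit $v$. With $w_v=M+|\ip vw|$,
\[
|\ip v{\psi(\cdot,t)}|\le w_v,\qquad|\ip v{\psi(\cdot,t+hv')-\psi(\cdot,t)}|\le|h|\,w_vw_{v'}
\]
whenever $v,v'$ are unit vectors and $t$, $t+hv'$ have norm at most $2$.
\item[(B3)] With $P_\theta^n$-probability at least $1-e^{-n/M}$, the function $\sum_i\rho(X_i,\cdot)$ is $(n/M)$-strongly convex on the ball of radius $1/M$ about $\theta$.
\item[(B4)] The Hellinger distance between $P_\theta$ and $P_{\theta'}$ is at most $M\|\theta-\theta'\|$.
\end{enumerate}

\begin{theorem}\label{thm:M}
Assume (B1)--(B4) and $n\ge Cd$, where $C$ depends only on $M$. There is one estimator $\tilde\theta$ such that
\[
R(\tilde\theta)\le C\sqrt{d/n}\qquad\text{and}\qquad S_m(\tilde\theta)\le C\,r(m)\quad\text{for all }1\le m\le n .
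\]
Moreover, under every $P_\theta$, with probability at least $1-e^{-d}$ we have $\tilde\theta(X)=\hat\theta(X)$ and $\eta_m(\tilde\theta,X)\le C\,r(m)$ for all $m$.
\end{theorem}

\begin{corollary}\label{cor:ex}
Consider linear regression with $N(0,1)$ errors or logistic regression, in each case with a sub-Gaussian covariate $\xi$ such that $\EE\xi\xi^\top=I_d$, or the location model $N(\theta,I_d)$. For $n\ge Cd$ and all $1\le m\le n$,
\[
c\,r(m)\le\inf\bigl\{S_m(T):R(T)\le C'\sqrt{d/n}\bigr\}\le C\,r(m),
\]
and one estimator attains the upper bound for all $m$. The constants $c,C,C'$ depend only on the sub-Gaussian norm of $\xi$.
\end{corollary}

\begin{remark}
Take a threshold of order $n^{-1/2}$, which is one standard error of a unit contrast. Solving $r(m)\asymp n^{-1/2}$ gives
\[
m\asymp\min\bigl\{n/d,\ \sqrt{n/\log(ed)}\bigr\}.
\]
With probability at least $1-e^{-d}$, it takes this many replacements to move $\tilde\theta$ by the threshold. In the mean square sense, no accurate estimator requires more. The unmodified M-estimator can be much more fragile. For Huber's loss of $\|x-t\|$ with tuning constant $h\asymp\sqrt d$, sending $m$ points far away in a suitable direction changes the gradient by at least $mh$. The gradient is $n$-Lipschitz, so $\eta_m\ge mh/n$, and about $\sqrt{n/d}$ replacements suffice.
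\end{remark}

\subsection{Replicated Designs}

\begin{theorem}\label{thm:rep}
There is an absolute integer $\kappa$ with the following property. For every $d$ there are $N=\kappa d$ vectors $\xi_1,\dots,\xi_N$ with $N^{-1}\sum_j\xi_j\xi_j^\top=I_d$ such that, in linear regression with $N(0,1)$ errors and covariate uniform on these vectors,
\[
c\,\frac{\sqrt m\,(nd)^{1/4}}n\le\inf\bigl\{S_m(T):R(T)\le C'\sqrt{d/n}\bigr\}\le C\,\frac{\sqrt m\,(nd)^{1/4}}n
\]
for $n\ge Cd$ and $\sqrt{n/d}\le m\le\sqrt{nd}$. The constants are absolute.
\end{theorem}

This rate is $\delta\sqrt{m/k}$ with $\delta=\sqrt{d/n}$ and $k=\sqrt{nd}$, so Corollary~\ref{cor:sqrt} is sharp. The replicated design and the Gaussian design have the same Fisher information, and both admit error $O(\sqrt{d/n}+k/n)$ under $k$ replacements. Yet at $m=d=n^{1/3}$ their optimal sensitivities differ by a factor of order $n^{1/6}/\sqrt{\log n}$.

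\subsection{An Exact Constant}

\begin{theorem}\label{thm:exact}
Let $P_\theta=N(\theta,I_d)$, $d=n^{\alpha+o(1)}$ and $m=n^{\gamma+o(1)}$, where $0<\alpha<\gamma<(1+\alpha)/2$. Every sequence of estimators with $R(T)\to0$ satisfies
\[
S_m(T)\ge(2+o(1))\,\frac mn\sqrt{2\log\frac{nd}{m^2}}.
\]
Equality holds for a sequence with $R(T)\le(1+o(1))\sqrt{d/n}$.
\end{theorem}

The lower bound is \eqref{eq:CR} itself. The upper bound avoids the factor $\sqrt2$ from Jung's theorem, a loss that is unavoidable in some other robust estimation problems \citep{ghp}.

\section{Concluding Remarks}\label{sec:end}

The optimal sensitivity of a statistical problem is determined by how fast the parameter can diffuse through uncontaminated samples. In regular models it lies between the information bound \eqref{eq:rate} and the square-root law, and linear regression reaches either end, depending on the design.

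The results have limits. Our estimators are not claimed to be computable in polynomial time, and the low-degree lower bounds of \citet{cdmm} for a related problem suggest caution. We assume a bounded parameter and do not impose equivariance. The estimators of Theorems~\ref{thm:dual}, \ref{thm:rep} and~\ref{thm:exact} depend on $m$, and we do not know whether a single estimator is optimal for all $m$ in every model.

\begin{thebibliography}{99}\small
\bibitem[Azar et~al.(2025)]{afn} E.~Azar, M.~J. Feldman and B.~Nadler. Robustness of OLS to sample removals: theoretical analysis and implications. arXiv:2512.23069, 2025.
\bibitem[B\u adoiu and Clarkson(2008)]{bc} M.~B\u adoiu and K.~L. Clarkson. Optimal core-sets for balls. \emph{Comput. Geom.}, 40:14--22, 2008.
\bibitem[Ball(1992)]{ball} K.~Ball. Markov chains, Riesz transforms and Lipschitz maps. \emph{Geom. Funct. Anal.}, 2:137--172, 1992.
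\bibitem[Bertsekas and Shreve(1978)]{bs} D.~P. Bertsekas and S.~E. Shreve. \emph{Stochastic Optimal Control: The Discrete Time Case}. Academic Press, 1978.
\bibitem[Boucheron et~al.(2013)]{blm} S.~Boucheron, G.~Lugosi and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem[Bourgain(1987)]{bourgain} J.~Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. \emph{Lecture Notes in Math.}, 1267:157--167, 1987.
\bibitem[Broderick et~al.(2020)]{bgm} T.~Broderick, R.~Giordano and R.~Meager. An automatic finite-sample robustness metric: when can dropping a little data make a big difference? arXiv:2011.14999, 2020.
\bibitem[Chakraborty et~al.(2026)]{clb} A.~Chakraborty, Y.~Luo and R.~F. Barber. Stability and accuracy trade-offs in statistical estimation. arXiv:2601.11701, 2026.
\bibitem[Chen et~al.(2018)]{cgr} M.~Chen, C.~Gao and Z.~Ren. Robust covariance and scatter matrix estimation under Huber's contamination model. \emph{Ann. Statist.}, 46:1932--1960, 2018.
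\bibitem[Chen et~al.(2026)]{cdmm} S.~Chen, J.~Ding, M.~Majid and W.~McKelvie. Computation-utility-privacy tradeoffs in Bayesian estimation. arXiv:2603.18254, 2026.
\bibitem[Davis(1984)]{davis} M.~H.~A. Davis. Piecewise-deterministic Markov processes. \emph{J. Roy. Statist. Soc. B}, 46:353--388, 1984.
\bibitem[Donoho and Liu(1988)]{dl} D.~L. Donoho and R.~C. Liu. The ``automatic'' robustness of minimum distance functionals. \emph{Ann. Statist.}, 16:552--586, 1988.
\bibitem[Fan(1953)]{fan} K.~Fan. Minimax theorems. \emph{Proc. Natl. Acad. Sci. USA}, 39:42--47, 1953.
\bibitem[Gupta et~al.(2023)]{ghp} S.~Gupta, S.~B. Hopkins and E.~Price. Beyond Catoni: sharper rates for heavy-tailed and robust mean estimation. arXiv:2311.13010, 2023.
\bibitem[Hampel et~al.(1986)]{hampel} F.~R. Hampel, E.~M. Ronchetti, P.~J. Rousseeuw and W.~A. Stahel. \emph{Robust Statistics: The Approach Based on Influence Functions}. Wiley, 1986.
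\bibitem[He and Simpson(1993)]{hs} X.~He and D.~G. Simpson. Lower bounds for contamination bias: globally minimax versus locally linear estimation. \emph{Ann. Statist.}, 21:314--337, 1993.
\bibitem[Huber(1964)]{huber} P.~J. Huber. Robust estimation of a location parameter. \emph{Ann. Math. Statist.}, 35:73--101, 1964.
\bibitem[Iverson et~al.(2026)]{ikms} V.~Iverson, G.~Kamath, A.~Mouzakis and A.~Smith. Robust statistical estimators with bounded empirical sensitivity. arXiv:2605.21860, 2026.
\bibitem[Ke and Avella Medina(2026)]{ke} T.~Ke and M.~Avella Medina. The threshold breakdown point. arXiv:2605.04317, 2026.
\bibitem[Kellerer(1984)]{kellerer} H.~G. Kellerer. Duality theorems for marginal problems. \emph{Z. Wahrsch. Verw. Gebiete}, 67:399--432, 1984.
\bibitem[Moitra and Rohatgi(2023)]{mr} A.~Moitra and D.~Rohatgi. Provably auditing ordinary least squares in low dimensions. In \emph{ICLR}, 2023.
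\bibitem[Nissim et~al.(2007)]{nrs} K.~Nissim, S.~Raskhodnikova and A.~Smith. Smooth sensitivity and sampling in private data analysis. In \emph{STOC}, 2007.
\bibitem[Przes{\l}awski and Yost(1989)]{py} K.~Przes{\l}awski and D.~Yost. Continuity properties of selectors and Michael's theorem. \emph{Michigan Math. J.}, 36:113--134, 1989.
\bibitem[Yatracos(1985)]{yatracos} Y.~G. Yatracos. Rates of convergence of minimum distance estimators and Kolmogorov's entropy. \emph{Ann. Statist.}, 13:768--774, 1985.
\end{thebibliography}

\appendix
\section{Proofs of Main Results}

The published results (F1)--(F5) that we use are stated in Section~\ref{sec:aux}.

\subsection{Proof of the Minimax Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Let $K=\sup_P\|\theta(P)\|$ and $D=D_{2m}(\lambda)$.

\emph{Step 1: The value of a walk.} Fix a walk $(\pi,Q)$, and let $\bar\theta(x)$ be the posterior mean of $\theta(P)$. For $T\in L^2(\bar P_\pi;H)$ put
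\begin{align*}
J(T)&=\EE\|T(X^0)-\theta(P)\|^2+\tfrac\lambda2\,\EE\|T(X^0)-T(X^1)\|^2\\
&=\EE\|\theta(P)\|^2-2\ip T{\bar\theta}+\ip T{(I+\lambda(I-Q))T},
\end{align*}
with inner products in $L^2(\bar P_\pi;H)$. The operator $Q$ is a self-adjoint contraction, and $(I+\lambda(I-Q))^{-1}=\EE Q^N$. Hence $J$ is minimized by $T=(\EE Q^N)\bar\theta$, which is bounded by $K$, and
\begin{equation}\label{eq:value}
\min_TJ(T)=\EE\|\theta(P)\|^2-\ip{\bar\theta}{(\EE Q^N)\bar\theta}=\tfrac12\EE\|\theta(P)-\theta(P')\|^2 .
\end{equation}
The last equality holds because $P'\sim\pi$ and $\EE\ip{\theta(P)}{\theta(P')}=\EE\ip{\bar\theta(X^0)}{\bar\theta(X^N)}$.

\emph{Step 2: Lower bound.} In a $2m$-walk, some sample is within distance $m$ of both $X^0$ and $X^1$. Thus $\|T(X^0)-T(X^1)\|\le\eta_m(T,X^0)+\eta_m(T,X^1)$, and
\[
J(T)\le\EE\|T(X^0)-\theta(P)\|^2+2\lambda\,\EE\,\eta_m(T,X^0)^2 .
\]
With \eqref{eq:value}, this gives $D\le2V_m(\lambda)$.

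\emph{Step 3: Finite submodels.} Fix $\varepsilon>0$ and a finite set $\mathcal F\subset\cP$. Let $\mathcal K$ be the set of pairs $(\pi,\Gamma)$, where $\pi$ is a prior on $\mathcal F$ and $\Gamma$ is a symmetric probability measure on the closed set $\{(x,x'):\dH(x,x')\le2m\}$ with marginals $\bar P_\pi$. By disintegration, each pair is a $2m$-walk, with $\Gamma$ the law of $(X^0,X^1)$.

The set $\mathcal K$ is convex and weakly compact. For Borel $T$ bounded by $K$, the functional $J(T)$ is convex in $T$ and affine in $(\pi,\Gamma)$. It is also continuous in $(\pi,\Gamma)$. This is clear for continuous $T$, and the general case follows by approximation in $L^2(\sum_{P\in\mathcal F}P^n)$, since that measure dominates all the marginals with density at most one. By (F1) and \eqref{eq:value}, one such $T$ has $J(T)\le D+\varepsilon$ on all of $\mathcal K$.

Let $\mathcal U$ be the convex set of Borel functions $u:\cX^n\to[0,4K^2]$ such that
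\begin{equation}\label{eq:pair}
\|T(x)-T(x')\|^2\le u(x)+u(x')\qquad\text{whenever }\dH(x,x')\le2m .
\end{equation}
Put $g(x,x')=\|T(x)-T(x')\|^2\,\II\{\dH(x,x')\le2m\}$. Given any coupling of $\bar P_\pi$ with itself, symmetrize it and move each pair $(x,x')$ with $\dH(x,x')>2m$ to $(x,x)$. This produces an element of $\mathcal K$ and does not change the integral of $g$.

If $g\le u_1\oplus u_2$, then $\min\{(u_1+u_2)/2,\,4K^2\}$ belongs to $\mathcal U$, because $g$ is symmetric and vanishes on the diagonal. So (F2) gives, for every $\pi$,
\[
\inf_{u\in\mathcal U}\sum_{P\in\mathcal F}\pi(P)\,\EE_P\bigl[\|T-\theta(P)\|^2+\lambda u\bigr]\le D+\varepsilon .
\]
A second application of (F1) gives one $u\in\mathcal U$ such that, for all $P\in\mathcal F$,
\begin{equation}\label{eq:cert}
\EE_P\bigl[\|T-\theta(P)\|^2+\lambda u\bigr]\le D+2\varepsilon .
\end{equation}

\emph{Step 4: The whole model.} Let $\nu$ be a probability measure that dominates all the $P^n$. Consider the elements of $L^2(\nu;H\times\RR)$ that have a Borel version $(T,u)$ with $\|T\|\le K$, $0\le u\le4K^2$ and \eqref{eq:pair}. They form a bounded convex set. It is closed: pass to a subsequence that converges almost everywhere, and put $(T,u)=(0,4K^2)$ on the exceptional set. Hence it is weakly compact. For each $P$, condition \eqref{eq:cert} defines a closed convex subset, and by Step 3 any finitely many of these subsets intersect. So one pair $(T,u)$ satisfies \eqref{eq:pair}, and satisfies \eqref{eq:cert} for all $P\in\cP$.

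\emph{Step 5: Arbitrary contamination.} By (F3), choose $x(y)\in\BH(y,m)$ with $u(x(y))\le\inf_{\BH(y,m)}u+\varepsilon/\lambda$, and put $\tilde T(y)=T(x(y))$. If $y\in\BH(x,m)$, then $\dH(x,x(y))\le2m$ and $u(x(y))\le u(x)+\varepsilon/\lambda$. Therefore
\[
\|\tilde T(y)-T(x)\|^2\le2u(x)+\varepsilon/\lambda .
\]
This applies also to $y=x$. It follows that
\[
\eta_m(\tilde T,x)^2\le8u(x)+4\varepsilon/\lambda,\qquad\|\tilde T(x)-\theta\|^2\le2\|T(x)-\theta\|^2+4u(x)+2\varepsilon/\lambda .
\]
Since $\lambda\ge1$, we get $V_m(\lambda)\le12(D+2\varepsilon)+6\varepsilon$. Let $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:escape}]
Write $\lambda_*=\lambda_m(\delta)$. By \eqref{eq:value}, $D_{2m}$ is nondecreasing in $\lambda$. For $\lambda>\lambda_*$, every $T$ has $R(T)^2+\lambda S_m(T)^2\ge V_m(\lambda)>\delta^2/2$, which gives the first claim. For the second, take $\lambda\in[1,\lambda_*)$ with $\lambda\ge13\lambda_*/16$, and use $V_m(\lambda)<13\delta^2$.
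\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sqrt}]
Let $(\pi,Q)$ be a $2m$-walk. Then $Q'=((I+Q)/2)^j$ defines a $2jm$-walk. Let $\mu$ be the spectral measure of $\bar\theta$ for the operator $(I-Q)/2$, which is supported in $[0,1]$, and let $\phi(t)=t/(1+t)$. By \eqref{eq:value}, the value of $Q$ at $j\lambda$ and the value of $Q'$ at $\lambda$ exceed the Bayes risk of $\pi$ by
\[
\int\phi(2j\lambda t)\,d\mu(t)\qquad\text{and}\qquad\int\phi\bigl(\lambda(1-(1-t)^j)\bigr)\,d\mu(t),
\]
respectively. We have $1-(1-t)^j\ge\phi(jt)$, and for $\lambda\ge1$,
\[
\phi(\lambda\phi(jt))=\frac{j\lambda t}{1+jt+j\lambda t}\ge\tfrac12\phi(2j\lambda t).
\]
Hence $D_{2m}(j\lambda)\le2D_{2jm}(\lambda)$, and Theorem~\ref{thm:dual} gives the first claim.

The estimator $T_0$ shows that $V_k(1)\le5\delta^2$. With $j=\lfloor k/m\rfloor\ge k/(2m)$ we obtain $V_m(j)\le240\delta^2<242\delta^2$, which gives the second claim.
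\end{proof}

\subsection{Proof of the Information Inequality}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
\emph{Step 1: Reduction.} Let $\ell(x)$ be the integrable bound in the definition of a test field. Multiply $b$ by $\II\{\ell\le q\}$, subtract its $P$-mean, mollify in $z$ at scale $1/q$, and multiply by a smooth cutoff in $z$ at radius $q$. As $q\to\infty$, the resulting $b$ and $f$ converge almost everywhere to the original ones. They are dominated by a multiple of $(\ell(x)+\int\ell\,dP)(1+\|z\|)$, while $T$ and $\eta$ are bounded. So we may assume that $b$ is smooth in $z$, that each of its derivatives is bounded, and that it vanishes for $z$ outside a compact set. Then $f$ is bounded and $\int f(x,z)\,dP(x)=0$.

\emph{Step 2: A stationary process.} Define a Markov process $(X(t),Z(t))$ as follows. Between jumps the sample is constant and
\[
\dot Z=-\sum_{i=1}^nb(X_i,Z).
\]
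At rate $f_-(X_i,Z)$, observation $i$ is replaced by a draw from the law whose $P$-density is proportional to $f_+(\cdot,Z)$. The rates are bounded, so the process is well defined.

We claim that $\mu=P^n\otimes N(0,I_k)$ is stationary. The deterministic flow acts on densities in $L^1(\mu)$ as a strongly continuous group, with generator $\mathcal L_0$. The jumps contribute a bounded operator $\mathcal L_1$. The density of the process therefore evolves under the semigroup generated by $\mathcal L_0+\mathcal L_1$. By the continuity equation, the constant density lies in the domain of $\mathcal L_0$, and
\[
\mathcal L_01=\sum_i\bigl(\dv_zb(x_i,z)-\ip z{b(x_i,z)}\bigr)=-\sum_if(x_i,z).
\]
Because $\int f_-\,dP=\int f_+\,dP$, jumps from $\mu$ arrive at $(x,z)$ with intensity $\sum_if_+(x_i,z)$. They leave with intensity $\sum_if_-(x_i,z)$. Thus $\mathcal L_11=\sum_if(x_i,z)$, which proves the claim.

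Start the process from $\mu$. The same intensities give, for sums over the jump times $t\le\tau$,
\begin{align}
\EE\sum_t\ip{AZ(t)}{T(X(t))-T(X(t-))}&=\tau\,\EE\Bigl[\ip{AZ}{T(X)}\sum_if(X_i,Z)\Bigr],\label{eq:j1}\\
\EE\sum_t\|AZ(t)\|\,\eta_m(T,X(t))&=\tau\,\EE\Bigl[\eta\,\|AZ\|\sum_if_+(X_i,Z)\Bigr].\label{eq:j2}
\end{align}
Since $f(\cdot,z)$ is centered, the right side of \eqref{eq:j1} is $\tau$ times the left side of \eqref{eq:flow}.

\emph{Step 3: Averaging over the last $m$ jumps.} Let $Y^j$ be the sample after $j$ jumps, with $Y^j=X(0)$ for $j\le0$. When $j$ jumps have occurred by time $t$, put
\[
\bar T(t)=\frac1m\sum_{l=0}^{m-1}T(Y^{j-l}),\qquad U(t)=T(X(t))-\bar T(t).
\]
Each jump changes one observation, so $\|U(t)\|\le\eta_m(T,X(t))$. At the $j$th jump, $\bar T$ changes by $(T(Y^j)-T(Y^{j-m}))/m$, which has norm at most $\eta_m(T,Y^j)/m$. The product rule for $\ip{AZ(t)}{U(t)}$ and $U(0)=0$ now give
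\begin{align*}
\sum_t\ip{AZ(t)}{T(X(t))-T(X(t-))}\le{}&\ip{AZ(\tau)}{U(\tau)}+\frac1m\sum_t\|AZ(t)\|\,\eta_m(T,X(t))\\
&+\int_0^\tau\|A\dot Z(t)\|\,\eta_m(T,X(t))\,dt .
\end{align*}
Take expectations, and use \eqref{eq:j1}, \eqref{eq:j2} and stationarity. The first term on the right has bounded expectation. Dividing by $\tau$ and letting $\tau\to\infty$ proves \eqref{eq:flow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CR}]
Projecting $T$ onto $\Theta$ increases neither $R$ nor $S_m$, so we may assume that $T$ is bounded. Write $S=S_m(T)$.

\emph{Step 1: Choice of $\theta$.} The map $\theta\mapsto\EE_\theta T$ is Lipschitz, and its divergence is $\EE_\theta\ip T{\sum_is_\theta(X_i)}$. On the boundary of $\Theta$ it differs from the identity by at most $\beta\varrho$. By the divergence theorem, its divergence has average at least $(1-\beta)d$ over $\Theta$. Fix an interior point $\theta$, with score $s=s_\theta$, at which
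\begin{equation}\label{eq:div}
\EE\Bigl\langle T(X),\sum_is(X_i)\Bigr\rangle=\EE\ip{\psi_T(X_1)}{s(X_1)}\ge(1-\beta)d .
\end{equation}

\emph{Step 2: The first term.} Let $J$ be a uniform random set of $m$ indices, and let $X'$ be obtained by resampling the observations in $J$. Then
\[
\frac mn(1-\beta)d\le\EE\Bigl\langle T(X)-T(X'),\sum_{i\in J}s(X_i)\Bigr\rangle\le S\sqrt{md\,\cI}.
\]

\emph{Step 3: The second term.} Write $p=p_a$ and $\chi(t)=\min\{\bar\Phi(|t|),\bar\Phi(a)\}/\varphi(t)$. This function is even, Lipschitz and bounded by $\sqrt{\pi/2}$. It satisfies $t\chi(t)-\chi'(t)=\sgn(t)\,\II\{|t|>a\}$ almost everywhere. Since $a\bar\Phi(a)\le\varphi(a)$,
\[
\int\chi^2\varphi\le\frac{2a\bar\Phi(a)^2}{\varphi(a)}+\frac\pi2\,p\le4p .
\]
Put $\sigma=\|s\|/\sqrt{d\,\cI}$, so that $\EE\sigma^2\le1$, and put $u=s/\|s\|$, taking any unit vector where $s=0$. Apply Theorem~\ref{thm:flow} with $A=I_d$ and with $b$ equal to $\sigma(x)u(x)\chi(\ip z{u(x)})$ minus its mean in $x$. Then $f$ equals
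\[
\sigma(x)\sgn(\ip z{u(x)})\,\II\{|\ip z{u(x)}|>a\}
\]
minus its mean in $x$. Both means vanish if $s$ is symmetric. As $\psi_T$ is centered, the left side of \eqref{eq:flow} is
\[
2\varphi(a)\,\EE[\sigma\ip{\psi_T}u]\ge2\varphi(a)(1-\beta)\sqrt{d/\cI}.
\]
We have $\EE[Z_1^2\mid|Z_1|>a]=1+a\varphi(a)/\bar\Phi(a)\le a^2+2$. Because $f$ is odd in $z$,
\[
\EE\bigl[\|Z\|f_+(x,Z)\bigr]=\tfrac12\EE\bigl[\|Z\|\,|f(x,Z)|\bigr]\le\tfrac12(\sigma(x)+\EE\sigma)\,p\sqrt{d+a^2+1},
\]
and the term $\EE\sigma$ is absent in the symmetric case. By the Cauchy--Schwarz inequality, the right side of \eqref{eq:flow} is at most
\[
S\Bigl(\zeta\,\frac nm\,p\sqrt{d+a^2+1}+2\sqrt{np}\Bigr).
\]
Rearranging gives \eqref{eq:CR}.

Finally, for $m\le\sqrt{nd}$, define $a_0$ by $p_{a_0}=m^2/(nd)$ and take $a=\min\{a_0,\sqrt d\}$. The denominator in \eqref{eq:CR} is then at most $\sqrt3+2$. Also $\varphi(a)/\bar\Phi(a)\ge\max\{a,\sqrt{2/\pi}\}$ and $1+a_0^2\ge c\log(e+nd/m^2)$. The last claim follows.
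\end{proof}

\subsection{Proofs for Convex M-estimators}

We first show that a statistic which is stable on a set of samples can be extended to all samples.

\begin{lemma}\label{lem:ext}
Let $\omega$ be a metric on $\cX^n$ that takes finitely many values, and let $\cG\subset\cX^n$ be nonempty. Suppose that $T:\cG\to\RR^d$ satisfies $\|T(x)-T(x')\|\le\omega(x,x')$. Then $T$ has an extension $\tilde T$ such that, for all $x\in\cG$ and $y,y'\in\cX^n$,
\[
\|\tilde T(y)-T(x)\|\le3\,\omega(x,y),\qquad\|\tilde T(y)-\tilde T(y')\|\le9\sqrt d\,\omega(y,y').
\]
\end{lemma}

\begin{proof}
Put $k(y)=\min_{x\in\cG}\omega(x,y)$ and
\[
h_y(t)=\sup_{x\in\cG}\{\|t-T(x)\|-\omega(x,y)\},\qquad K(y)=\{t:h_y(t)\le2k(y)\}.
\]
If $x_0$ attains $k(y)$ and $t_0=T(x_0)$, then $h_y(t_0)\le k(y)$. So $K(y)$ is nonempty, compact and convex. Each of its points is within $\omega(x,y)+2k(y)\le3\omega(x,y)$ of $T(x)$, for every $x\in\cG$.

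Let $\varepsilon=\omega(y,y')>0$, $k=k(y)$ and $t\in K(y')$. Then $h_y(t)\le2k+3\varepsilon$, and so $\|t-t_0\|\le3k+3\varepsilon$. With $q=3\varepsilon/(k+3\varepsilon)$, convexity gives $h_y((1-q)t+qt_0)\le2k$. This point of $K(y)$ is within $q(3k+3\varepsilon)\le9\varepsilon$ of $t$. Thus $K(y)$ and $K(y')$ are at Hausdorff distance at most $9\varepsilon$.

Let $\tilde T(y)$ be the Steiner point $\EE[Z\max_{t\in K(y)}\ip Zt]$, where $Z\sim N(0,I_d)$. By Gaussian integration by parts it is the mean of the maximizer, so it lies in $K(y)$. For unit $v$,
\[
\ip v{\tilde T(y)-\tilde T(y')}\le9\varepsilon\,\EE\bigl[|\ip vZ|\,\|Z\|\bigr]\le9\varepsilon\sqrt d .\qedhere
\]
\end{proof}

When $\cG$, $T$ and $\omega$ are Borel, $k(y)$ and $h_y(t)$ are universally measurable in $y$, and hence so is $\tilde T$.

\begin{proof}[Proof of Theorem~\ref{thm:M}]
Write $\Psi_x(t)=\sum_i\psi(x_i,t)$, $\tau_a(z)=\sgn(z)(|z|-a)_+$ and $F_{a,v,t}=\tau_a(\ip v{\psi(\cdot,t)})$.

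\emph{Step 1: Typical samples.} Let $\cG_\theta$ be the set of samples that have the property in (B3) and satisfy
\begin{align}
\|\Psi_x(\theta)\|&\le C\sqrt{nd},\label{eq:g1}\\
\sum_{i\in J}w_v(x_i)&\le C\Bigl(\sqrt{|J|d}+|J|\sqrt{\log(en/|J|)}\Bigr),\label{eq:g2}\\
\Bigl|\sum_iF_{a,v,t}(x_i)-n\EE_\theta F_{a,v,t}\Bigr|&\le C\bigl(\sqrt{nd}\,e^{-ca^2}+d+a\bigr)\label{eq:g3}
\end{align}
for all unit $v$, nonempty index sets $J$, integers $a\ge1$ and $\|t\|\le2$. We claim that each of the four requirements fails with probability at most $e^{-3d}$, so that $P_\theta^n(\cG_\theta)\ge1-e^{-d}$.

For (B3) this follows from $n\ge Cd$. For \eqref{eq:g1}, use the sub-Gaussian tail bound and a $\frac12$-net of the sphere with at most $5^d$ points. For \eqref{eq:g2}, note that $\sup_v\sum_J|\ip v{w(x_i)}|$ is the maximum of $\|\sum_J\pm w(x_i)\|$ over signs, and that $\|\EE_\theta w\|\le C$. Apply the same tail bound, with a union bound over the net and the at most $(2en/j)^j$ signed sets of each size $j$.

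For \eqref{eq:g3}, allow $\|v\|\le1$. If $(v,t)$ and $(v',t')$ are at distance $\delta$, then (B2) bounds $|F_{a,v,t}-F_{a,v',t'}|$ by $\delta$ times a variable of bounded sub-exponential norm. The difference also vanishes outside an event of probability $Ce^{-ca^2}$. By the Cauchy--Schwarz inequality, its $q$th absolute moment is at most $q!\,(C\delta)^qe^{-ca^2}$. By (F4), the two centered sums differ by more than $C\delta(\sqrt{nu}\,e^{-ca^2}+u)$ with probability at most $2e^{-u}$. Chain from $v=0$, where $F=0$, along $2^{-j}$-nets of cardinality $e^{Cjd}$, taking $u=Cj(d+a)$ at level $j\ge1$. The increments sum to at most $C(\sqrt{n(d+a)}\,e^{-ca^2}+d+a)$, which gives \eqref{eq:g3} after decreasing $c$. For large $C$, the failure probabilities sum over $j$ and $a$ to at most $e^{-3d}$.

For $x\in\cG_\theta$, strong convexity and \eqref{eq:g1} show that $\hat\theta(x)$ exists, is unique, and satisfies
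\begin{equation}\label{eq:loc}
\|\hat\theta(x)-\theta\|\le C\sqrt{d/n}\le1/(2M).
\end{equation}
By convexity, $\|\Psi_x(t)\|\ge(n/M)\min\{\|t-\hat\theta(x)\|,1/(2M)\}$. Hence
\begin{equation}\label{eq:inv}
\|t-\hat\theta(x)\|\le C\|\Psi_x(t)\|/n\qquad\text{for }\|t\|\le2 .
\end{equation}

\emph{Step 2: Pairs of typical samples.} Let $x\in\cG_\theta$ and $x'\in\cG_{\theta'}$, with $\dH(x,x')=m\ge1$. Put $t=\hat\theta(x)$, $L=\log(e+nd/m^2)$ and $\Delta=\Psi_{x'}(t)-\Psi_x(t)=\Psi_{x'}(t)$. By \eqref{eq:inv}, $\|\hat\theta(x)-\hat\theta(x')\|\le C\|\Delta\|/n$. By (B1), $\|\Delta\|\le2Mm\sqrt d$.

If $m\le d$, then $\log(en/m)\le2L$. So (B2) and \eqref{eq:g2} give $\|\Delta\|\le C(\sqrt{md}+m\sqrt L)$.

If $m>d$, choose a unit $v$ with $\ip v\Delta=\|\Delta\|$, and write $F=F_{a,v,t}$. Since $|z-\tau_a(z)|\le a$, inequality \eqref{eq:g3} for both samples gives
\[
\|\Delta\|\le2am+C(\sqrt{nd}\,e^{-ca^2}+d+a)+n|\EE_\theta F-\EE_{\theta'}F| .
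\]
The second moment of $F$ is at most $Ce^{-ca^2}$ under both laws. By (B4), the Cauchy--Schwarz inequality and \eqref{eq:loc},
\[
n|\EE_\theta F-\EE_{\theta'}F|\le Ce^{-ca^2}n\|\theta-\theta'\|\le Ce^{-ca^2}\bigl(\sqrt{nd}+\|\Delta\|\bigr).
\]
Take $a=\lceil C_1\sqrt L\rceil$ with $C_1$ large. Then the coefficient of $\|\Delta\|$ on the right is at most $1/2$, and $\sqrt{nd}\,e^{-ca^2}\le m$. So $\|\Delta\|\le Cm\sqrt L$.

Together these bounds give $\|\hat\theta(x)-\hat\theta(x')\|\le C\,r(m)$.

\emph{Step 3: Extension.} The function $r$ is nondecreasing and $r(m)/m$ is nonincreasing. With $r(0)=0$, it follows that $\omega=C\,r(\dH)$ is a metric. Let $\cG$ be the union of the sets $\cG_\theta$ over a countable dense subset of $\Theta$, and let $\tilde\theta$ be the extension of $\hat\theta$ from $\cG$ given by Lemma~\ref{lem:ext}. It is bounded, so by (B4) it suffices to prove the conclusions for $\theta$ in the dense subset.

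On $\cG$ we have $\tilde\theta=\hat\theta$ and $\eta_m\le C\,r(m)$. Everywhere we have $\eta_m\le C\sqrt d\,r(m)$. Thus
\[
S_m(\tilde\theta)^2\le C(1+de^{-d})\,r(m)^2\le C\,r(m)^2 .
\]
For the risk, let $W$ be the Hamming distance from $X$ to $\cG_\theta$. Since $r(j)\le C(\sqrt{d/n}+j/n)$, Lemma~\ref{lem:ext} and \eqref{eq:loc} give $\|\tilde\theta(X)-\theta\|\le C(\sqrt{d/n}+W/n)$. The Efron--Stein inequality gives $\operatorname{Var}W\le n/2$. As $\PP(W=0)\ge1/2$, we have $\EE W^2\le2\operatorname{Var}W\le n$. This proves the risk bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
\emph{Upper bound.} For location, use Huber's loss of $\|x-t\|$ with tuning constant $3\sqrt d+1$, and take $w=x-\theta$. Conditions (B1), (B2) and (B4) are immediate. Condition (B3) holds because, with probability at least $1-e^{-cn}$, half of the observations are within $3\sqrt d$ of $\theta$.

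For regression, multiply Huber's loss with tuning constant $1$, or the logistic loss, by $\II\{\|\xi\|\le A_0\sqrt d\}$. Then $\psi$ is $\xi$ times this indicator times a function that is bounded by $1$, is $1$-Lipschitz in $\ip t\xi$, and has conditional mean zero at $t=\theta$. This gives (B1) and (B2) with $w=\xi$. The squared Hellinger distance is at most $C\,\EE\ip{\theta-\theta'}\xi^2$, which gives (B4).

For (B3), take a unit $v$ and $\|t-\theta\|\le1/M$, and consider the event
\[
|\ip v\xi|\ge\tfrac12,\qquad|\ip{t-\theta}\xi|\le\tfrac14,\qquad\|\xi\|\le A_0\sqrt d,\qquad|\ip\theta\xi|\le A_0 .
\]
In the linear model, require also that the error is at most $1/2$ in absolute value. For large $A_0$ and $M$, the Paley--Zygmund and Chebyshev inequalities show that the event has probability at least $c$. On it, the second derivative of the loss at $t$ in the direction $v$ is at least $c$. These events form a class of VC dimension $O(d)$, so (F5) gives (B3). Now apply Theorem~\ref{thm:M}.

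\emph{Lower bound.} The three models satisfy (A) with $\cI=1$, and $R(T)\le1/2$ when $n\ge Cd$. So Theorem~\ref{thm:CR} covers $m\le\sqrt{nd}$. By monotonicity in $m$, it covers $m\le C_2\sqrt{nd}$ for any fixed $C_2$.

For larger $m$ we have $r(m)\le Cm/n$, and the usual two-point argument applies. Take $\|\theta-\theta'\|=cm/n$, so that $P_\theta$ and $P_{\theta'}$ are within $m/(4n)$ in total variation. Couple the two samples so that they differ in at most $m$ places with probability at least $3/4$. Then $\frac34cm/n\le2R(T)+S_m(T)$, which suffices when $C_2$ is large.
\end{proof}

\subsection{Proof for Replicated Designs}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
\emph{Step 1: The design.} Draw $N=\kappa d$ standard Gaussian vectors. For large $\kappa$, two properties hold together with positive probability. The second moment matrix has spectrum in $[1/4,4]$, by the standard net argument. By (F5), for every unit $v$, at least half of the vectors have inner product at least $1/2$ with $v$ in absolute value. Whitening gives distinct vectors $\xi_j$ with $N^{-1}\sum_j\xi_j\xi_j^\top=I_d$, such that for each unit $v$ at least half of them satisfy $|\ip v{\xi_j}|\ge1/4$. Consequently $d_{\mathrm{TV}}(P_\theta,P_{\theta'})\ge c\|\theta-\theta'\|$ on $\Theta$.

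\emph{Step 2: Upper bound.} The set on which the density of $P_\theta$ exceeds that of $P_{\theta'}$ is determined by the signs of two linear functions of the observation. So these sets form a class $\mathcal A$ of VC dimension $O(d)$. Following \citet{yatracos}, let $T_0(y)$ minimize $\sup_{E\in\mathcal A}|\hat P_y(E)-P_t(E)|$ over $t\in\Theta$, where $\hat P_y$ is the empirical law. For $y\in\BH(X,k)$,
\[
d_{\mathrm{TV}}(P_{T_0(y)},P_\theta)\le2\sup_{E\in\mathcal A}|\hat P_X(E)-P_\theta(E)|+2k/n .
\]
By (F5), the hypothesis of Corollary~\ref{cor:sqrt} holds with $\delta=C(\sqrt{d/n}+k/n)$. Take $k=\lfloor\sqrt{nd}\rfloor$.

\emph{Step 3: Lower bound.} Project $T$ onto $\Theta$, and choose $\theta$ as in \eqref{eq:div} with $\beta=1/2$. The score is $e\xi$, where $e$ is the regression error. Put $a_j=\EE[\psi_T(X_1)\,e\,\II\{\xi=\xi_j\}]$. Then $\sum_j\ip{a_j}{\xi_j}\ge d/2$ and $\sum_j\|\xi_j\|^2=Nd$, so $\sum_j\|a_j\|^2\ge1/(4\kappa)$.

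Let $k=\lceil m\sqrt{N/n}\rceil$, so that $k\le N$ and $k\le2m\sqrt{N/n}$. Relabel so that $a_1,\dots,a_k$ have the largest norms. Then
\[
h^2:=\sum_{j\le k}\|a_j\|^2\ge\frac k{4\kappa N}.
\]
Apply Theorem~\ref{thm:flow} with the matrix $A$ whose columns are $a_1/h,\dots,a_k/h$. Let $b(x,z)$ be $e$ times the $j$th basis vector of $\RR^k$ if $\xi=\xi_j$ with $j\le k$, and zero otherwise. In the first case $f=ez_j$, so the left side of \eqref{eq:flow} equals $h$.

We have $\EE[\|AZ\|\,|Z_j|]\le1$. The sum of $|e_i|$ over the observations with covariate in $\{\xi_1,\dots,\xi_k\}$ has $L^2$ norm at most $2nk/N$, since $nk/N\ge1$. Also $\EE\|A\sum_ib(X_i,Z)\|^2=n/N$. Therefore
\[
h\le S_m(T)\Bigl(\frac{2nk}{mN}+\sqrt{\frac nN}\Bigr)\le5\,S_m(T)\sqrt{\frac nN}.
\]
Hence $S_m(T)\ge c\sqrt{k/n}\ge c\sqrt m\,(nd)^{1/4}/n$.
\end{proof}

\subsection{Proof of the Exact Constant}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
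Let $L=\log(nd/m^2)$, which is of order $\log n$, and fix $\varepsilon\in(0,1)$. For the lower bound, use \eqref{eq:CR} with $\zeta=1/2$, $\cI=1$, $\beta=R(T)$ and $a^2=2(1-\varepsilon)L$. Then $a^2/d\to0$ and $m^2/(ndp_a)\to0$, so $S_m(T)\ge(2-o(1))am/n$. Let $\varepsilon\downarrow0$.

For the upper bound, put $a^2=2(1+\varepsilon)L$ and $p=e^{-a^2/2}$, and fix an integer $k\ge3$. Constants may depend on $\varepsilon$ and $k$. For unit vectors $v_1,\dots,v_k$ and $z\in\RR^d$, define
\[
g_j(z)=\ip{v_j}z\min\Bigl\{1,\frac a{\max_l|\ip{v_l}z|}\Bigr\},\qquad f_j(z)=\ip{v_j}z-g_j(z).
\]
Then $|g_j|\le a$. The function $f_j$ is odd, is bounded by $(\max_l|\ip{v_l}z|-a)_+$, and is $3$-Lipschitz in the vector $(\ip{v_l}z)_l$ for the supremum norm.

\emph{Step 1: Typical samples.} Write $\bar x$ for the sample mean. Let $\cG_\theta$ be the set of samples with
\[
\|\bar x-\theta\|\le2\sqrt{d/n},\qquad\Bigl\|\sum_{i\in J}(x_i-\theta)\Bigr\|\le\sqrt{nd},\qquad\Bigl|\sum_if_j(x_i-t)\Bigr|\le m
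\]
for all $|J|\le2m$, all $v_1,\dots,v_k$ and $j$, and all $\|t-\theta\|\le8\sqrt{d/n}$. We claim that $P_\theta^n(\cG_\theta)\ge1-n^{-10}$ for large $n$. The first two conditions follow from Gaussian concentration and a union bound, since $\sqrt{md}+m\sqrt{\log n}=o(\sqrt{nd})$.

For the third, fix $v_1,\dots,v_k$ and $t$. Since $a\|t-\theta\|\to0$, the variable $f_j(X_1-t)$ is nonzero with probability at most $Cp$, and its $q$th absolute moment is at most $Cp\,q!$. Its mean vanishes at $t=\theta$ and is $Cp$-Lipschitz in $t$. So the sum has mean $O(p\sqrt{nd})=o(m)$. By (F4), it deviates from its mean by $m/2$ with probability at most $2\exp(-c\min\{m^2/(np),m\})$. Both $m^2/(np)=de^{\varepsilon L}$ and $m$ exceed $d$ by a power of $n$. A net of mesh $n^{-3}$ in $(v_1,\dots,v_k,t)$ has $\exp(O(d\log n))$ points, and the discretization error is $o(1)$ when $\max_i\|X_i-\theta\|\le n$. This proves the claim.

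If $x\in\cG_\theta$, $x'\in\cG_{\theta'}$ and $\dH(x,x')\le2m$, the first two conditions give
\[
\|\theta-\theta'\|\le6\sqrt{d/n}+(2m/n)\|\theta-\theta'\|.
\]
So $\|\theta-\theta'\|\le8\sqrt{d/n}$, and the third condition applies to both samples with $t=\theta$.

\emph{Step 2: The estimator.} Let $\cG=\bigcup_\theta\cG_\theta$. For $y\in\cG$ put $T(y)=\bar y$. Otherwise let $T(y)$ be the center of the smallest ball containing
\[
E(y)=\{\bar x:x\in\cG\cap\BH(y,m)\},
\]
or zero if this set is empty. Let $x\in\cG$ and $y\in\BH(x,m)$. If $y\in\cG$, take all the $v_j$ in the direction of $\bar x-\bar y$. The decomposition $\ip{v_j}\cdot=g_j+f_j$ gives $n\|T(x)-T(y)\|\le2am+2m$. If $y\notin\cG$, then $\|T(x)-T(y)\|$ is at most the circumradius $h$ of $E(y)$.

\emph{Step 3: The circumradius.} The number $h^2$ is the largest variance of a probability measure on the closure of $E(y)$. The empirical variance of $k$ independent draws from a maximizer has mean $(1-1/k)h^2$. Hence there are $x^1,\dots,x^k\in\cG\cap\BH(y,m)$ whose means have circumradius $h_k\ge h\sqrt{1-2/k}$. This is a core-set in the sense of \citet{bc}.

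The circumcenter of these $k$ means is a convex combination of those at distance $h_k$ from it. So, if $h_k>0$, there are probability weights $q_j$ and unit vectors $v_j$ with $\sum_jq_jv_j=0$ and $\sum_jq_j\ip{v_j}{\bar x^j}=h_k$. For these vectors, $\sum_jq_jg_j$ vanishes identically. Choose $t$ with $x^1\in\cG_t$. Then
\[
nh_k=\sum_jq_j\sum_i\bigl[g_j(x_i^j-t)-g_j(y_i-t)\bigr]+\sum_jq_j\sum_if_j(x_i^j-t)\le2am+m .
\]
Thus $\eta_m(T,x)\le(2a+2)m/(n\sqrt{1-2/k})$ on $\cG$.

Finally, project $T$ onto $\Theta$. The complement of $\cG$ then contributes $O(n^{-5})$ to $R(T)$ and $S_m(T)$, and on $\cG$ the estimator is the projected sample mean. Letting $\varepsilon\downarrow0$ and $k\to\infty$ slowly with $n$ completes the proof.
\end{proof}

\subsection{Technical Auxiliary Results}\label{sec:aux}

\begin{enumerate}
\item[(F1)] \citep{fan} Let $\mathcal K$ be a compact convex set and $\mathcal T$ a convex set. If $J:\mathcal K\times\mathcal T\to\RR$ is continuous and concave in its first argument and convex in its second, then $\max_{\mathcal K}\inf_{\mathcal T}J=\inf_{\mathcal T}\max_{\mathcal K}J$.

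\item[(F2)] \citep{kellerer} Let $\mu$ be a probability measure on a Polish space, and let $g$ be a bounded Borel function of two variables. The supremum of $\int g$ over couplings of $\mu$ with itself equals the infimum of $\int(u_1+u_2)\,d\mu$ over integrable Borel functions with $g\le u_1\oplus u_2$, meaning $g(x,x')\le u_1(x)+u_2(x')$ for all $x,x'$.

\item[(F3)] \citep[Proposition 7.50]{bs} Let $E$ be a Borel subset of a product of Polish spaces with nonempty sections $E_y$, and let $u$ be bounded and Borel. For every $\varepsilon>0$ there is a universally measurable selection $x(y)\in E_y$ with $u(x(y))\le\inf_{E_y}u+\varepsilon$.

\item[(F4)] \citep[Theorem 2.10]{blm} Let $Y_1,\dots,Y_n$ be i.i.d.\ with $\EE|Y_1|^q\le q!\,\sigma^2h^{q-2}$ for all integers $q\ge2$. Then $|\sum_i(Y_i-\EE Y_i)|\le C(\sigma\sqrt{nu}+hu)$ with probability at least $1-2e^{-u}$.

\item[(F5)] \citep[Chapters 6 and 13]{blm} For a class of sets of VC dimension $V\ge1$, the uniform deviation of the empirical measure of $n$ i.i.d.\ observations is at most $C\sqrt{(V+u)/n}$ with probability at least $1-e^{-u}$.
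\end{enumerate}

\end{document}
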